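\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wc}{wc}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prj}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Lef}{\mathbb{L}}
\newcommand{\DM}{\mathrm{DM}_{\mathrm{gm}}}
\newcommand{\DMe}{\mathrm{DM}_{\mathrm{gm}}^{\mathrm{eff}}}
\newcommand{\Bir}{\mathcal{B}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
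\newtheorem*{conjS}{Conjecture S}
\newtheorem*{conjR}{Conjecture R}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\centerline{\LARGE Bloch's Conjecture for Singular Varieties}
\vspace{4pt}
\centerline{\LARGE and Conservativity of Motives}
\vspace{22pt}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Bloch's conjecture, extended to singular varieties, predicts that all points
of a connected complex projective variety without holomorphic forms of positive
degree are rationally equivalent. We show that this statement, even if required
only for normal varieties, is equivalent to a generalized Bloch conjecture for
arbitrary correspondences, and that it implies the conservativity conjecture for
all geometric motives over $\C$. A companion conjecture for cohomological
0-cycles implies in addition the Lefschetz standard conjecture in degree two.
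\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

The Albanese variety accounts for that part of the Chow group of 0-cycles which
is seen by 1-forms. For singular varieties it was constructed by Esnault,
Srinivas and Viehweg \cite{ESV}, and Russell \cite{Ru} described it through its
dual 1-motive. By Mumford \cite{Mu}, forms of higher degree detect 0-cycles that
the Albanese variety misses. Conjectures of Bloch type say that there are no
further obstructions to rational equivalence. For smooth surfaces with $p_g=0$ a
proof has been announced in \cite{OAI}.

In this paper we determine how strong these conjectures become once
singularities are allowed. Although they concern only 0-cycles and mention no
correspondences, they turn out to imply the conservativity conjecture and part
of the standard conjectures, see Theorems \ref{main1}--\ref{main4}. Our main
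tool is a substitute for the Albanese variety for forms of odd degree.

The opposite direction is the familiar one. Yin and Zhu \cite{YZ} use
conservativity to study 0-cycles on open surfaces. Burke \cite{Bu} and Burke,
Popa and Shen \cite{BPS} support their conjectures on singular varieties by
conjectures on mixed motives. For smooth general complete intersections, the
relation between the generalized Bloch and Hodge conjectures was studied by
Voisin \cite{Vo}.

\subsection{Leitfaden}

We work over $\C$ and with rational coefficients. For a projective variety $X$
let $\Omega^p(X)=F^pH^p(X,\C)$; if $X$ is smooth, this is the space of
holomorphic $p$-forms. Let $\Omega(X)$ be the sum over $p\geq0$ and
$\Omega^+(X)$ the sum over $p>0$.

A singular variety has a homological and a cohomological group of 0-cycles. The
first is the usual Chow group $\CH_0(X)$. The following conjecture is stated by
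Burke \cite[Conjecture D]{Bu} for $X$ of pure dimension; he also shows that it
is equivalent to its integral form.

\begin{conjS}
If $X$ is a connected projective variety with $\Omega^+(X)=0$, then
$\CH_0(X)=\Q$.
\end{conjS}

Singularities allow us to identify points with each other, whereas a
correspondence imposes linear relations among several points. Linear relations
become identifications on a symmetric power. In general this creates new forms,
but it creates only exterior products if all forms have odd degree
(Section~\ref{sec:sym}). Even degrees are reached by multiplying with an
elliptic curve, which is then removed by degeneration. This leads to
(cf.\ Section~\ref{sec:equiv}):

\begin{theorem}\label{main1}
The following statements are equivalent:
\begin{itemize}
\item[(a)] Conjecture S holds for normal irreducible projective varieties.
\item[(b)] Conjecture S holds for all connected projective varieties.
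\item[(c)] Let $\gamma$ be a correspondence between smooth projective varieties
$T$ and $S$, taking 0-cycles on $T$ to 0-cycles on $S$. If
$\gamma^*:\Omega(S)\to\Omega(T)$ is injective, then
$\gamma_*:\CH_0(T)\to\CH_0(S)$ is surjective.
\end{itemize}
\end{theorem}

Let $\DMe\subset\DM$ be Voevodsky's categories of effective and of all geometric
motives over $\C$. For the conjectures in the next statement see \cite{Ay} and
\cite{Ki}. The proof is in Section~\ref{sec:cons}.

\begin{theorem}\label{main2}
Conjecture S for normal varieties has the following consequences.
\begin{itemize}
\item[(i)] \emph{(Effectivity)} If no Hodge type $(p,0)$ occurs in the cohomology
of $M\in\DMe$, then $M\cong M'(1)$ for some $M'\in\DMe$.
\item[(ii)] \emph{(Conservativity)} A motive $M\in\DM$ with zero Betti
realization is zero.
\item[(iii)] The motives of smooth projective surfaces and of smooth complete
intersections are finite dimensional in the sense of Kimura and O'Sullivan.
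\end{itemize}
\end{theorem}

As cohomological group of 0-cycles on a projective variety $X$ of pure dimension
$d$ we take $H^{2d}(X,\Q(d))=\Hom(M(X),\Q(d)[2d])$. It is the homotopy invariant
counterpart of the Levine-Weibel Chow group used in \cite{ESV} and \cite{Ru}.
Here the question is whether the singularities contribute anything.

\begin{conjR}
Let $\pi:\wt X\to X$ be a resolution of a projective variety of pure dimension
$d$. If $\pi^*$ is injective on $\gr_F^{d-p}H^{2d-p}(X,\C)$ for every $p$, then
$\pi^*:H^{2d}(X,\Q(d))\to\CH_0(\wt X)$ is injective.
\end{conjR}

For $p=1$ the hypothesis says that the generalized Albanese variety of $X$
contains no torus. This formulation is ours. It is modelled on Srinivas's
extension of the Bloch-Beilinson conjectures to singular varieties \cite{Sr} and
on \cite[Conjecture G]{BPS}. We show (cf.\ Section~\ref{sec:coh}):

\begin{theorem}\label{main3}
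Conjecture R implies Conjecture S. It also implies the Lefschetz standard
conjecture in degree two for all smooth projective varieties. In particular, it
implies that all smooth projective threefolds satisfy the standard conjectures
and have finite dimensional motives.
\end{theorem}

Finally, granting the standard conjectures, we can say exactly what the two
conjectures amount to (cf.\ No.~\ref{sec:converse}). Here $\Lef$ denotes the
Lefschetz motive.

\begin{theorem}\label{main4}
Assume the Lefschetz standard conjecture. Then each of the Conjectures S and R is
equivalent to the conjunction of
\begin{itemize}
\item[(K)] Every Chow motive is finite dimensional.
\item[(G)] An effective homological motive in whose cohomology no Hodge type
$(p,0)$ occurs is divisible by $\Lef$.
\end{itemize}
\end{theorem}

These theorems are implications between conjectures; we do not prove
Conjecture S or R. We also do not know whether the case of smooth varieties
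suffices in Theorem~\ref{main1}, or whether Conjecture R implies the Lefschetz
standard conjecture in all degrees. Nothing below depends on \cite{OAI}.

\section{Prerequisites}\label{sec:pre}

A variety is a reduced separated scheme of finite type, over $\C$ unless another
field is named. It need not be connected or of pure dimension. Chow groups and
motives have rational coefficients. Motives are covariant, and $\Lef=\Q(1)[2]$.
For the basic properties of $\DM$ we refer to \cite{MVW}.

\subsection{Holomorphic Forms on Singular Varieties}

For $X$ projective, $H^p(X)$ has weights $\leq p$ and Hodge types $(i,j)$ with
$i,j\geq0$. Hence $\Omega^p(X)$ is the $(p,0)$-part of $\gr^W_pH^p(X)$. The
following facts are then consequences of the K\"unneth formula and of the weight
spectral sequence \cite[\S 8]{De}.
\begin{itemize}
\item[($\Omega1$)] $\Omega(X)$ is a graded commutative algebra,
$\Omega(X\times Y)=\Omega(X)\otimes\Omega(Y)$, and $\Omega(X/G)=\Omega(X)^G$ for
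a finite group $G$.
\item[($\Omega2$)] If $X_0\to X$ and $(p_1,p_2):X_1\to X_0\times_XX_0$ are
surjections from smooth projective varieties, then $\Omega(X)$ is the kernel of
$p_1^*-p_2^*:\Omega(X_0)\to\Omega(X_1)$. In particular, pull-back along any
surjection of projective varieties is injective.
\end{itemize}

\subsection{Maps Factoring through Rational Equivalence}

\begin{definition}
A map $\lambda$ from the points of a projective variety $X$ to a $\Q$-vector
space is \emph{admissible} if its linear extension to 0-cycles factors through
$\CH_0(X)$.
\end{definition}

Thus $\CH_0(X)=\Q$ means that every admissible map is constant.

\begin{lemma}\label{descent}
Let $q:X'\to X$ be a surjection of projective varieties. A map $\lambda$ on $X$
is admissible if and only if $\lambda\circ q$ is admissible.
\end{lemma}

\begin{proof}
One direction is proper push-forward. For the other, let $f$ be a non-zero
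rational function on an irreducible curve $C\subset X$. If $C'\subset X'$ is a
curve mapping onto $C$ with degree $e$, then $q_*\dv(f\circ q)=e\dv(f)$.
\end{proof}

\subsection{Birational Correspondences}\label{sec:bir}

For smooth projective $T$ and $S$, where $T$ has components $T_l$, put
\[ \Cor(T,S)=\bigoplus_l\CH_0\bigl(S_{\C(T_l)}\bigr). \]
This is the group of morphisms of Chow motives $M(T)\to M(S)$ modulo the cycles
that dominate no component of $T$, or equivalently modulo the morphisms that
factor through $N\otimes\Lef$ with $N$ effective \cite{KS}. Such cycles act as
zero on 0-cycles and on forms. The groups $\Cor(T,S)$ are the morphisms of an
additive category. We denote its idempotent completion by $\Bir$.

The next lemma is the argument of Bloch and Srinivas \cite{BS}.

\begin{lemma}\label{generic}
Let $u:\bigoplus_l\CH_{a_l}(A_l)\to\CH_0(S)$ be induced by finitely many
correspondences between smooth projective varieties, all defined over a countable
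field $k\subset\C$. If $u$ is surjective over $\C$, it is surjective over every
finitely generated extension $K$ of $k$. In particular, $\gamma\in\Cor(T,S)$ has
a right inverse as soon as $\gamma_*$ is surjective.
\end{lemma}

\begin{proof}
Embed $K$ into $\C$ over $k$. A 0-cycle on $S_K$ has a preimage over some
finitely generated extension of $K$. Spread it out over a smooth $K$-variety,
restrict to a closed point and take the normalized trace. For the last assertion
apply this to the generic points of $S$.
\end{proof}

\begin{lemma}\label{effective}
Let $T$ and $S$ be connected, $\gamma\in\Cor(T,S)$ and $s\in S$. There are a
generically finite surjection $h:T'\to T$ with $T'$ smooth, projective and
connected, morphisms $f_1,\dots,f_a:T'\to S$ with $a\geq1$, and integers $n>0$
and $c$ such that
\[ [f_1]+\dots+[f_a]=n\,\gamma\circ[h]+c\,[s]\qquad\text{in }\Cor(T',S). \]
\end{lemma}

\begin{proof}
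We may assume $\dim S>0$. Choose $n$ such that $n\gamma$ is represented by an
integral cycle. Over the algebraic closure of $\C(T)$, this cycle and $s$ lie on
an irreducible curve. By Riemann-Roch on its normalization, $n\gamma+c[s]$ is
rationally equivalent to a non-zero effective cycle for large $c$. Its points
and the rational equivalence are defined over a finite extension of $\C(T)$. Let
$T'$ be a model of this extension on which the points become morphisms.
\end{proof}

\section{Collapsing a Subvariety}\label{sec:collapse}

A subvariety cannot in general be contracted to a point. As far as forms and
0-cycles are concerned, it can be contracted after multiplying by $\Prj^1$.

\begin{proposition}\label{collapse}
Let $W$ be a normal irreducible projective variety and $T\subset W$ a non-empty
closed subset. There are a normal irreducible projective variety $X$ and a
morphism $\iota:W\to X$ with the properties
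\begin{itemize}
\item[(1)] $\iota^*$ embeds $\Omega^+(X)$ into the kernel of
$\Omega^+(W)\to\Omega^+(T)$.
\item[(2)] Every admissible map on $W$ that vanishes on $T$ is the pull-back of
an admissible map on $X$.
\end{itemize}
\end{proposition}

\begin{proof}
Embed $V=W\times\Prj^1$ into a projective space with coordinates $x_j$, and put
$T_0=T\times0$. Choose homogeneous polynomials $g_i$ of degree $e$ whose common
zeroes on $V$ are $T_0$, and a homogeneous polynomial $s$ of degree $e+1$ that
vanishes identically on no component of $T_0$. Consider the rational map from
$V$ to a projective space with coordinates $y_{ij}=g_ix_j$ and $y_0=s$. Let $V'$
be the normalization of the closure of its graph, and let
\[ V'\overset{q}{\lra}X\lra X' \]
be the Stein factorization of the map onto the image $X'$. Let $p:V'\to W$ be
the projection. The morphism $V'\to V$ is an isomorphism outside $T_0$. We define
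$\iota$ as the restriction of $q$ to $W\times\infty$.

Let $o\in X'$ be the point where all $y_{ij}$ vanish, and $F\subset V'$ its
fibre. Then $F$ lies over $T_0$ and maps onto it, because its image contains the
dense subset $T_0\cap\{s\neq0\}$. The equations $y_{ij}x_l=y_{il}x_j$ hold on
$V'$. Hence any other fibre of $V'\to X'$ lies over a single point of $V$. So if
$\lambda$ is admissible on $W$ and vanishes on $T$, then $\lambda\circ p$ is
constant on the fibres of $q$. Now (2) follows from Lemma~\ref{descent}.

For (1) take a resolution $\wt W\to W$ and a smooth projective modification
$\wt V$ of $\wt W\times\Prj^1$ which maps to $V'$ and is an isomorphism outside
$\wt W\times0$. Restriction of forms from $\wt V$ to $\wt W\times\infty$ is
bijective. For $\omega\in\Omega^+(X)$ the forms $q^*\omega$ and
$p^*\iota^*\omega$ agree on $\wt W\times\infty$, so they are equal by
($\Omega2$). As $q^*$ is injective, so is $\iota^*$. Moreover $q(F)$ is finite,
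so $p^*\iota^*\omega$ vanishes on $F$. Since $F\to T$ is surjective,
$\iota^*\omega$ vanishes on $T$.
\end{proof}

\section{Symmetric Powers in Place of Albanese Varieties}\label{sec:sym}

The forms on a high symmetric power of a curve are those of its Jacobian, an
exterior algebra. The reason is only that 1-forms have odd degree; the same
parity argument underlies Kimura's theory \cite{Ki}. We use it to replace a sum
of morphisms by a single morphism.

\begin{definition}\label{odd}
A normal irreducible projective variety $Z$ is \emph{odd} if $\Omega^p(Z)=0$ for
all even $p>0$.
\end{definition}

\begin{proposition}\label{sym}
Let $Z$ be odd and $r=\dim\Omega^+(Z)>0$. Let $f_1,\dots,f_a:T\to Z$ be morphisms
from an irreducible projective variety such that $\theta=\sum f_j^*$ is injective
on $\Omega^+(Z)$. Let $J$ be the $ar$-th symmetric power of $Z$. Then
$\Omega(J)\cong\bigwedge\Omega^+(Z)$, and pull-back along
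\[ g:T^r\lra J,\qquad(t_1,\dots,t_r)\longmapsto\sum_{l,j}[f_j(t_l)] \]
is injective on $\Omega(J)$.
\end{proposition}

\begin{proof}
Put $R=\Omega^+(Z)$. Then $\Omega(Z)=\C\oplus R$, and $R\cdot R=0$ by parity. For
$\omega\in R$ let $\hat\omega=\sum_i\pr_i^*\omega\in\Omega(J)$. By ($\Omega1$),
$\Omega(J)$ is spanned by the symmetrizations of the tensors
$\omega_1\otimes\dots\otimes\omega_m\otimes1\otimes\dots\otimes1$ with
$\omega_i\in R$. Such a symmetrization is a multiple of
$\hat\omega_1\cdots\hat\omega_m$. Thus we have a surjection of algebras
$\bigwedge R\to\Omega(J)$.

It remains to see that its composition with $g^*$ is injective. Every non-zero
ideal of $\bigwedge R$ contains $\bigwedge^rR$, so it is enough to consider the
product over a basis $\omega_1,\dots,\omega_r$. We have
$g^*\hat\omega=\sum_l\pr_l^*\theta(\omega)$. Hence the component of
$g^*(\hat\omega_1\cdots\hat\omega_r)$ in $\Omega^+(T)^{\otimes r}$ is
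\[ \sum_{\sigma\in\mathfrak{S}_r}\sgn(\sigma)\,
\theta(\omega_{\sigma(1)})\otimes\dots\otimes\theta(\omega_{\sigma(r)}). \]
This is non-zero, as the $\theta(\omega_i)$ are linearly independent.
\end{proof}

\begin{proposition}\label{oddcase}
Assume Conjecture S for normal varieties. Let $Z$ be odd, and let
$f_1,\dots,f_a:T\to Z$, $a\geq1$, be morphisms from an irreducible projective
variety such that $\sum f_j^*$ is injective on $\Omega^+(Z)$. Then every
admissible map $\lambda$ on $Z$ with $\sum\lambda\circ f_j=0$ is zero.
\end{proposition}

\begin{proof}
If $\Omega^+(Z)=0$, then $\lambda$ is constant and $a\lambda=0$. Otherwise take
$g:T^r\to J$ from Proposition~\ref{sym}. The map
$\Lambda(\sum[z_i])=\sum\lambda(z_i)$ on $J$ is admissible by
Lemma~\ref{descent}, and it vanishes on $g(T^r)$. Apply
Proposition~\ref{collapse} to $g(T^r)\subset J$. We get a normal variety $X$
with $\Omega^+(X)=0$ to which $\Lambda$ extends. By Conjecture S the map
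$\Lambda$ is constant, hence zero. Finally $ar\lambda(z)=\Lambda(ar[z])=0$.
\end{proof}

\section{From Singular Varieties to Correspondences}\label{sec:equiv}

\subsection{Forms of Top Degree}

\begin{proposition}\label{top}
Assume Conjecture S for normal varieties. Let $S$ be smooth, projective and
connected of dimension $m\geq1$, and $H\subset S$ a smooth hyperplane section. If
$\gamma\in\Cor(T,S)$ is such that $\gamma^*$ is injective on $\Omega^m(S)$, then
$\CH_0(S)$ is spanned by $\gamma_*\CH_0(T)$ and the points of $H$.
\end{proposition}

\begin{proof}
Fix $s\in H$. Apply Lemma~\ref{effective} to each component of $T$, which we may
assume non-empty, and let $T'$ be the product of the resulting varieties. We
obtain morphisms $f_1,\dots,f_a:T'\to S$ with
\[ \sum_j[f_j(t)]\in\gamma_*\CH_0(T)+\Q[s]\qquad\text{for all }t\in T'. \]
The map $\sum f_j^*$ is injective on $\Omega^m(S)$, since the components of $T$
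contribute to distinct K\"unneth components of $\Omega^+(T')$.

Suppose $m$ is odd. By the weak Lefschetz theorem the kernel of
$\Omega^+(S)\to\Omega^+(H)$ is $\Omega^m(S)$. So collapsing $H$
(Proposition~\ref{collapse}) gives $\iota:S\to Z$ with $Z$ odd. Let $\lambda$ be
the tautological map from $S$ to the quotient of $\CH_0(S)$ by the span in
question. It extends to $Z$, and Proposition~\ref{oddcase} for the morphisms
$\iota\circ f_j$ shows $\lambda=0$.

Suppose $m$ is even, and let $E$ be any elliptic curve. A form on $S\times E$
that vanishes on $S\times0$ and on $H\times E$ lies in
$\Omega^m(S)\otimes\Omega^1(E)$, which has odd degree. We collapse
$(S\times0)\cup(H\times E)$ and argue as before with the morphisms
$f_j\times\id_E$. It follows that $\CH_0(S\times E)$ is spanned by the images of
$\CH_0(T\times E)$, $\CH_0(H\times E)$ and $\CH_0(S\times0)$. We conclude by
Lemma~\ref{cancel} below, applied to the correspondence from $T\sqcup H$ to $S$.
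\end{proof}

\begin{lemma}\label{cancel}
Let $\delta\in\Cor(T,S)$. Suppose that for every elliptic curve $E$ the group
$\CH_0(S\times E)$ is spanned by $(\delta\times\id)_*\CH_0(T\times E)$ and
$\CH_0(S\times0)$. Then $\delta_*:\CH_0(T)\to\CH_0(S)$ is surjective.
\end{lemma}

\begin{proof}
Fix $z\in S$, and a countable algebraically closed field $k\subset\C$ over which
$S$, $T$, $z$ and a cycle representing $\delta$ are defined. Put $L=k(t)$,
$c=(1+t)/(1-t)$ and $a=c^2-1$. Let $\mathcal{E}$ be the family of projective
cubics
\[ y^2=x^3+x^2+u(x-a) \]
over a neighbourhood of $u=0$ in $\Aff^1_L$. As $a\neq0$, the total space is
smooth along the fibre $E_0$ over $u=0$, and we may assume that all other fibres
are smooth. There are the zero section $O$ and the section $P=(a,ca)$. The fibre
$E_0$ is nodal. The function $(y-x)/(y+x)$ identifies its smooth locus with
$\mathbb{G}_m$ and takes the values $t$ at $P$ and $1$ at $O$.

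The two points of $\Prj^1$ above the node are rationally equivalent. Hence the
triangle $M(\Prj^1)\to M(E_0)\to\Q[1]$ given by the normalization splits. Choose
a section $\ell:\Q[1]\to M(E_0)$. Composition with $\ell$ sends the class of
$\mathcal{O}(P-O)|_{E_0}$ to its gluing constant
$t^{\pm1}\in L^*\otimes\Q=H^1(L,\Q(1))$.

For $Y$ smooth and projective of pure dimension $n$ over $k$, let $\rho_Y$ be the
composition
\[ \CH^{n+1}(Y\times\mathcal{E})\lra H^{2n+2}(Y\times E_0,\Q(n+1))
\overset{\ell^*}{\lra}H^{2n+1}(Y_L,\Q(n+1))\lra\CH_0(Y), \]
where the last map is the residue at $t=0$. It commutes with correspondences in
the variable $Y$, and $\rho_S(z\times(P-O))=\pm z$.

We claim that $\rho_Y$ kills the cycles supported in closed fibres. This is clear
for $u\neq0$. A cycle on $Y\times E_0$ comes from $Y\times\Prj^1_L$. So it is a
sum of exterior products with $[E_0]$ and with $[O\cap E_0]$. Both classes vanish
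on $\mathcal{E}$, being the divisors of $u$ on $\mathcal{E}$ and on $O$. Thus
$\rho_Y$ is defined on $\CH_0(Y\times E)$, where $E$ is the generic fibre of
$\mathcal{E}$, an elliptic curve over $K=L(u)$.

Embed $K$ into $\C$ over $k$. By hypothesis and Lemma~\ref{generic} there are
0-cycles $\alpha$, $\beta$ over $K$ with
$z\times(P-O)=(\delta\times\id)_*\alpha+\beta\times O$. Projecting to $S$ gives
$\beta=-\delta_*\pr_{T*}\alpha$. So $z\times(P-O)=(\delta\times\id)_*\alpha'$ for
some $\alpha'$, and $\pm z=\delta_*\rho_T(\alpha')$.
\end{proof}

\subsection{Forms of Arbitrary Degree}

\begin{proof}[Proof of Theorem~\ref{main1}]
(b)$\Rightarrow$(a) is trivial.

(a)$\Rightarrow$(c). We use induction on $\dim S$ and on the number of components
of maximal dimension. If $\dim S=0$, the assertion is linear algebra. Otherwise
write $S=S_1\sqcup S_2$, where $S_1$ is a component of maximal dimension. Let
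$H\subset S_1$ be a smooth hyperplane section, $S'=H\sqcup S_2$, and
$j:S'\to S$ the inclusion. By Proposition~\ref{top} the images of $\gamma_*$ and
$j_*$ span $\CH_0(S)$. By Lemma~\ref{generic} there are $\sigma\in\Cor(S,T)$ and
$\tau\in\Cor(S,S')$ with $\gamma\sigma+j\tau=\id_S$. Put
\[ \gamma'=(\tau\gamma,\ \id-\tau j)\in\Cor(T\sqcup S',S'). \]
If $\gamma'^*\omega=0$, then $\gamma^*\tau^*\omega=0$, so $\tau^*\omega=0$ and
$\omega=j^*\tau^*\omega=0$. By induction $\gamma'_*$ is surjective. On the other
hand $j\gamma'=(\gamma-\gamma\sigma\gamma,\ \gamma\sigma j)$ factors through
$\gamma$. Hence the image of $j_*$ lies in the image of $\gamma_*$, and
$\gamma_*$ is surjective.

(c)$\Rightarrow$(b). Let $X$ be connected with $\Omega^+(X)=0$. Choose
$p_1,p_2:X_1\to X_0$ as in ($\Omega2$) and a point $x_0\in X_0$. The
correspondence $([p_1]-[p_2],[x_0])$ from $X_1\sqcup\{x_0\}$ to $X_0$ is
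injective on forms, hence surjective on 0-cycles. So the quotient $\CH_0(X)$ of
$\CH_0(X_0)$ is spanned by the image of $x_0$.
\end{proof}

\section{Effectivity and Conservativity}\label{sec:cons}

We use the weight complex of Bondarko \cite{Bo}. It assigns to $M\in\DMe$ a
bounded complex $\wc(M)$ of effective Chow motives, well defined up to homotopy.
We need two facts.
\begin{itemize}
\item[(W1)] The cohomology of the complex of Hodge structures $H^p(\wc(M))$ is
$\gr^W_pH^*(M)$. This is the degeneration at $E_2$ of the weight spectral
sequence \cite{Bo} for the Hodge realization \cite{Hu}.
\item[(W2)] If the complexes $\CH_0(\wc(M)_K)$ are exact for all function fields
$K$ over $\C$, then $M\cong M'(1)$ with $M'\in\DMe$ \cite[Theorem~3.2.1]{BoS}.
\end{itemize}
The deductions of (ii) from (i) and of (iii) from (ii) below are standard,
cf.\ \cite{Ay}.

\begin{proof}[Proof of Theorem~\ref{main2}]
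By Theorem~\ref{main1} and Lemma~\ref{generic}, a morphism between varieties in
$\Bir$ which is injective on forms has a right inverse. The same follows for all
morphisms of $\Bir$: add the identity of a complement of the target, and compose
with a projection from a variety onto the source.

(i) By (W1) the complex $\Omega(\wc(M))$ is exact. So the last differential of
$\wc(M)$ has a right inverse in $\Bir$, and we can split off a contractible
complex containing the last term. By induction on the length, $\wc(M)$ is
contractible in $\Bir$. Applying $\Cor(T,-)$ for all $T$ gives the hypothesis of
(W2).

(ii) After a twist $M$ is effective. By (i) it is of the form $M_c(c)$ with $M_c$
effective, for every $c$. If $Y$ is smooth and projective, $N$ is effective and
$c>\dim Y$, then $\Hom(N(c),M(Y)[i])=0$ for all $i$, by duality and the vanishing
of motivic cohomology in negative weights. Since $M$ is built from finitely many
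$M(Y)$, we get $\Hom(M_c(c),M)=0$ for large $c$. Thus $\id_M=0$.

(iii) A Chow motive whose cohomology lies in a single degree has an exterior or
symmetric power without cohomology. By (ii) it is finite dimensional. The motive
of a smooth complete intersection is the sum of such a motive and of powers of
$\Lef$. Surfaces satisfy the Lefschetz standard conjecture \cite{Kl}, so they are
covered by Lemma~\ref{kimura} below.
\end{proof}

\begin{lemma}\label{kimura}
Assume conservativity. If the Lefschetz standard conjecture holds in dimension
$\leq n$, then the motives of smooth projective varieties of dimension $\leq n$
are finite dimensional.
\end{lemma}

\begin{proof}
Let $Y$ be connected of dimension $n$ with a smooth hyperplane section $H$. By
induction $M(H)$ is finite dimensional. The homological motives of $Y$ and $H$
generate a semisimple abelian category with K\"unneth projectors \cite{Kl},
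\cite{An}. By the Lefschetz theorems, the part of degree $\neq n$ of the
homological motive of $Y$ is a summand of a sum of twists of the motive of $H$.
Homologically trivial endomorphisms of finite dimensional motives are nilpotent
\cite{Ki}, so this summand lifts to a finite dimensional Chow motive $N$. There
are morphisms $N\to M(Y)\to N$ whose composition is the identity on cohomology.
By conservativity the composition is invertible. Hence $M(Y)=N\oplus N'$, where
$N'$ has cohomology only in degree $n$ and is therefore finite dimensional.
\end{proof}

\section{Cohomological Chow Group of Points}\label{sec:coh}

Write $H^i_c(X,\Q(j))=\Hom(M^c(X),\Q(j)[i])$. For any variety $Z$ one has
\begin{equation}\label{vanish}
\begin{aligned}
H^i_c(Z,\Q(j))&=0&&\text{for }i>j+\dim Z,\\
\gr_F^jH^i_c(Z,\C)&=0&&\text{for }i>j+\dim Z.
\end{aligned}
\end{equation}

\begin{definition}\label{PhiPsi}
For a variety $X$ of pure dimension $d$ put
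\[ \Psi(X)=H_c^{2d-1}(X,\Q(d-1)),\qquad
\Phi(X)=\bigoplus_p\gr_F^{d-p}W_{2d-p-1}H_c^{2d-p}(X,\C). \]
\end{definition}

By \eqref{vanish} and localization, an open dense subset $U\subset X$ gives
surjections $\Psi(U)\to\Psi(X)$ and $\Phi(U)\to\Phi(X)$. They are bijective if
$X\setminus U$ has codimension $\geq2$.

\subsection{Gluing along Exceptional Divisors}

\begin{lemma}\label{residue}
Assume Conjecture R. If $U$ is quasi-projective of pure dimension $d$ and
$\Phi(U)=0$, then $\Psi(U)=0$.
\end{lemma}

\begin{proof}
We double a compactification along its boundary, as in \cite{BK}. Let $\bar U$
be a projective closure, embedded with coordinates $v$ in such a way that
$\bar U\setminus U$ is the zero set of a tuple $h$ of linear forms. Let $X$ be
the union of the two copies $\{(v:0)\}$ and $\{(v:h(v))\}$ of $\bar U$. The first
copy is a retract of $X$, and its complement is isomorphic to $U$. Hence
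$\Phi(X)=\Phi(\bar U)\oplus\Phi(U)=0$, and $\Psi(U)$ is a summand of $\Psi(X)$.

The kernel of $H^i(X)\to H^i(\wt X)$ is $W_{i-1}H^i(X)$ \cite[8.2.5]{De}. So
$\Phi(X)=0$ is the hypothesis of Conjecture R. Let $\xi\in\Psi(X)$. Choose a
countable field $k$ over which $X$ and $\xi$ are defined, and $t\in\C$
transcendental over $k$. The product $\xi\cdot\{t\}\in H^{2d}(X,\Q(d))$ vanishes
on $\wt X$, because $H^{2d-1}(\wt X,\Q(d-1))=0$. By Conjecture R it is zero. With
rational coefficients, motivic cohomology injects under extension of the base
field, so the product is zero over $k(t)$. Its residue at $t=0$ is $\pm\xi$.
\end{proof}

\begin{proposition}\label{glue}
Assume Conjecture R. Let $i:D\to A$ be the inclusion of a smooth divisor in a
smooth projective variety of pure dimension. Let $T_l$ be finitely many smooth
connected projective varieties, and $\gamma_l=\sum_j[f_{lj}]$ non-empty sums of
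morphisms $f_{lj}:T_l\to D$. Suppose that no non-zero $\omega\in\Omega(D)$
satisfies $i_*\omega=0$ in $H^*(A,\C)$ and $\gamma_l^*\omega=0$ for all $l$. Then
\[ \CH_0(D)=i^*\CH_1(A)+\sum_l\gamma_{l*}\CH_0(T_l). \]
\end{proposition}

\begin{proof}
Hypothesis and conclusion do not change if $A$ and $D$ are multiplied by a
projective space. So we may assume that the $f_{lj}$ are closed embeddings with
pairwise disjoint images of positive codimension in $D$. Let $d=\dim A$ and
$U=A\setminus D$.

Blow up all these images in $A$ and delete the proper transform of $D$. What
remains of the exceptional divisor of $f_{lj}$ is an affine bundle over $T_l$.
Over a suitable dense open $T_l^\circ\subset T_l$ it is a copy $E_{lj}$ of
$E_l=T_l^\circ\times\Aff^{d-1-\dim T_l}$, for every $j$. Deleting the rest of the
exceptional divisors, we get a smooth quasi-projective variety
$U'=U\cup\coprod E_{lj}$. The scheme-theoretic inverse image of $D$ in $U'$ is
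$\coprod E_{lj}$.

Let $\nu:U'\to X$ be obtained by identifying, for each $l$, all the $E_{lj}$ with
$E_l$. By \cite[Th\'eor\`eme~5.4]{Fe} this push-out is a variety, $\nu$ is
finite, and every finite subset of $X$ lies in an affine open set. We have
$X=U\cup\coprod E_l$.

We compute $\Psi(X)$ and $\Phi(X)$. The localization sequence for $U\subset A$
shows that
\[ \Psi(U)=\CH_0(D)/i^*\CH_1(A),\qquad
\Phi(U)^\vee=\{\omega\in\Omega(D):i_*\omega=0\}. \]
For the second formula we used that $\gr_F^{d-p}H^{2d-p-1}(D)$ is dual to
$\Omega^{p-1}(D)$. By \eqref{vanish}, $\Psi(X)$ and $\Phi(X)$ are the cokernels
of the boundary maps
\[ \bigoplus_lH_c^{2d-2}(E_l,\Q(d-1))\lra\Psi(U),\qquad
\bigoplus_{l,p}\gr_F^{d-p}H_c^{2d-p-1}(E_l,\C)\lra\Phi(U). \]
As $\nu$ is proper, the boundary map for $E_l\subset X$ is the sum of the
boundary maps for the $E_{lj}\subset U'$. Under Poincar\'e duality the latter are
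induced by the morphisms $M(E_{lj})(1)[1]\to M(U)$ of the Gysin triangle. This
triangle is natural for the transversal morphism
$(U',\coprod E_{lj})\to(A,D)$. So they are the compositions of
$M(D)(1)[1]\to M(U)$ with the maps induced by
$E_{lj}\to T_l\xrightarrow{f_{lj}}D$. The points of $E_l$ generate $\CH_0(T_l)$,
and $\Omega^{p-1}(T_l)$ injects into $F^{p-1}H^{p-1}(E_l)$. Therefore
\begin{align*}
\Psi(X)&=\CH_0(D)\Big/\Bigl(i^*\CH_1(A)+\sum_l\gamma_{l*}\CH_0(T_l)\Bigr),\\
\Phi(X)^\vee&=\{\omega\in\Omega(D):i_*\omega=0,\ \gamma_l^*\omega=0
\text{ for all }l\}=0.
\end{align*}

It remains to make $X$ quasi-projective. Choose a dense affine open set
$V\subset X$ containing the generic points of the $E_l$. By Chow's lemma in the
form \cite[Corollaire~5.7.14]{RG} there is a quasi-projective modification of $X$
which is an isomorphism over $V$. All points of codimension one outside $V$ are
smooth, so it is an isomorphism outside a closed subset of codimension $\geq2$.
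Deleting this subset changes neither $\Phi$ nor $\Psi$. Now Lemma~\ref{residue}
gives $\Psi(X)=0$.
\end{proof}

\subsection{Lefschetz Standard Conjecture in Degree Two}

In this subsection a linear map between rational cohomology groups is called
algebraic if it is induced by a cycle. The reformulation of the Lefschetz
conjecture in degree two in terms of cycles on the product with a surface is well
known, see \cite{Ch}.

\begin{proposition}\label{leftinverse}
Assume Conjecture R. Let $Y$ be smooth, projective and connected of dimension
$n\geq3$, and $H\subset Y$ a smooth linear section of dimension two. Then the
restriction $g:H^2(Y)\to H^2(H)$ has an algebraic left inverse.
\end{proposition}

\begin{proof}
\emph{Step 1.} The algebraic endomorphisms of $H^2(H)$ form a semisimple algebra,
since they are stable under the adjoint for a polarization. The maps $g\sigma$,
with $\sigma:H^2(H)\to H^2(Y)$ algebraic, form a right ideal. It is generated by
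an idempotent $g\sigma_0$. As $g$ is injective, the image $I$ of $\sigma_0$
contains the image of every algebraic $\sigma$, and $\sigma_0g$ is the identity
on $I$. The Hodge substructure $I$ contains all divisor classes. By the Lefschetz
theorem on $(1,1)$-classes it suffices to show that $I_\C$ contains $H^{0,2}(Y)$,
or equivalently $H^{2,0}(Y)$.

\emph{Step 2: the case $n=3$.} Let $e$ be the algebraic idempotent on $H^*(H)$
which is $\id-g\sigma_0$ on $H^2(H)$ and zero in the other degrees. Let $B$ be
its image. Note that
\begin{equation}\label{orth}
eg\sigma=0\qquad\text{for every algebraic }\sigma:H^2(H)\to H^2(Y).
\end{equation}
Suppose that some $y\in H^{0,2}(Y)$ is not in $I_\C$. Then $v_1=eg(y)$ is
non-zero. Complete it to a basis $v_1,\dots,v_b$ of $B^{0,2}$. We consider
\[ i:D=H^b\lra A=Y\times H^{b-1}. \]
Let $\Theta$ be a correspondence on $D$ inducing the projector onto
$\bigwedge^bB\subset H^{2b}(D)$, that is, $e^{\otimes b}$ followed by
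antisymmetrization. The forms $\omega\in\Omega(D)$ with $\Theta^*\omega=\omega$
make up a line, dual to $\bigwedge^bB^{0,2}$. For a generator $\omega$ we have
\[ \langle i_*\omega,\ y\otimes v_2\otimes\dots\otimes v_b\rangle
=\langle\omega,\ \Theta(g(y)\otimes v_2\otimes\dots\otimes v_b)\rangle
=\langle\omega,\ v_1\wedge\dots\wedge v_b\rangle\neq0. \]
So Proposition~\ref{glue} applies to a point $s\in D$ together with the sum of
morphisms which Lemma~\ref{effective} attaches to $\id-\Theta$ and $s$. It gives
\[ \CH_0(D)=i^*\CH_1(A)+(\id-\Theta)_*\CH_0(D)+\Q[s]. \]
By Lemma~\ref{generic}, applied to the generic point of $D$, the diagonal
decomposes as
\[ \id_D=i^*\circ\Sigma+(\id-\Theta)\circ\Sigma'+c\,[D\times s]+\Sigma'', \]
where $\Sigma''$ does not dominate the first factor and $\Sigma$ induces a map
$H^*(D)\to H^*(A)$ of degree zero. The last three terms pull $\omega$ back to
zero. Hence the endomorphism $\varphi=\Theta\,i^*\Sigma\,\Theta$ of $H^*(D)$
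satisfies $\varphi^*\omega=\omega$. It is not nilpotent, so
$\Tr\varphi^m\neq0$ for some $m\geq1$.

Put $\Sigma_1=\Sigma\,\Theta\,\varphi^{m-1}$. On cohomology we have
\[ \Tr(i^*\Sigma_1)=\Tr\varphi^m\neq0,\qquad\Sigma_1=\Sigma_1\circ(e\otimes\id). \]
Restrict the cycle $\Sigma_1$ on $(H\times H^{b-1})\times(Y\times H^{b-1})$ to
the diagonal of $H^{b-1}$, and push it forward to $H\times Y$. The resulting
algebraic map $\sigma$ is the partial trace of $\Sigma_1$. Only even degrees
contribute to these traces. Thus $\sigma=\sigma e$ and
$\Tr(g\sigma)=\Tr(i^*\Sigma_1)\neq0$. But
$\Tr(g\sigma e)=\Tr(eg\sigma)=0$ by \eqref{orth}, a contradiction.

\emph{Step 3: the case $n\geq4$.} We use induction and the usual pencil argument.
Take a general pencil of hyperplane sections $Y_t$ containing $H$. Its base locus
is smooth; let $\wt Y$ be the blowing up of $Y$ along it. By induction the
restriction from the geometric generic member to $H$ has an algebraic left
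inverse. Average the corresponding cycle over its Galois conjugates and take the
closure in $H\times\wt Y$. This gives an algebraic map
$\sigma:H^2(H)\to H^2(\wt Y)$ with $\sigma(\alpha|_H)|_{Y_t}=\alpha|_{Y_t}$ for
general $t$ and all $\alpha\in H^2(Y)$. Now $H^{2,0}(\wt Y)=H^{2,0}(Y)$ injects
into $H^{2,0}(Y_t)$. Hence the push-forward of $\sigma$ to $Y$ is surjective on
$H^{2,0}$, and we conclude by Step 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $X$ be connected and projective with $\Omega^+(X)=0$. Choose
$p_1,p_2:X_1\to X_0$ as in ($\Omega2$), with $X_0$ of pure dimension, and a point
$x_0\in X_0$. Let $A=X_0\times\Prj^1$ and $D=X_0\times\{0,\infty\}$. The forms on
$D$ killed by $i_*$ are the pairs $(\omega,-\omega)$. So by ($\Omega2$),
Proposition~\ref{glue} applies to the point $(x_0,0)$ and the sums
$[(p_1,0)]+[(p_2,\infty)]$ on the components of $X_1$. The surjection
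\[ \CH_0(D)\lra\CH_0(X)/\Q[x_0],\qquad(z,z')\longmapsto z-z' \]
kills the images of these correspondences and $i^*\CH_1(A)$. Hence it is zero.
This proves Conjecture S.

Now let $\sigma_0$ be the left inverse from Proposition~\ref{leftinverse}, and
$\ast$ the reflection of $H^2(H)$ in the hyperplane class. The form
$\langle\,\cdot\,,\ast\,\cdot\,\rangle$ is a polarization up to sign. So it is
non-degenerate on the image of the injective transpose $\sigma_0^t$, and
$\sigma_0\circ\ast\circ\sigma_0^t:H^{2n-2}(Y)\to H^2(Y)$ is an algebraic
isomorphism. By the Cayley-Hamilton theorem, the inverse of the Lefschetz
isomorphism $H^2(Y)\to H^{2n-2}(Y)$ is then algebraic.

The Lefschetz conjecture is known in degrees zero and one, so it follows for
threefolds. In characteristic zero it implies the other standard conjectures
\cite{Kl}. Finite dimensionality follows from Theorem~\ref{main2} and
Lemma~\ref{kimura}.
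\end{proof}

\subsection{The Converse}\label{sec:converse}

\begin{proof}[Proof of Theorem~\ref{main4}]
Conjecture R implies Conjecture S by Theorem~\ref{main3}. Conjecture S implies
(K) by Theorem~\ref{main2} and Lemma~\ref{kimura}. Under (K), idempotents and
isomorphisms lift from homological motives to Chow motives. By
Theorem~\ref{main1}, an effective Chow motive without forms is zero in $\Bir$,
hence divisible by $\Lef$. This gives (G).

Conversely assume (K) and (G); then (G) holds for Chow motives as well. Let $X$
be projective of pure dimension $d$ with $\Phi(X)=0$. Choose a hyperresolution
$X_\bullet\to X$ with $\dim X_c\leq d-c$, such that the $d$-dimensional part of
$X_0$ is $\wt X$ \cite{GNPP}. There is a spectral sequence
\[ E_1^{c,q}=H^q(X_c,\Q(d))\Longrightarrow H^{c+q}(X,\Q(d)). \]
It is enough to show $E_2^{c,2d-c}=0$ for $c>0$.

Homological motives are semisimple by the standard conjecture. So a differential
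of the complex $M(X_\bullet)$ which is non-zero on cohomology induces an
isomorphism between non-zero summands. By (K) these split off as a contractible
complex of Chow motives. Repeating this, we reach a homotopy equivalent complex
$P_\bullet$ with homologically trivial differentials, in which $P_c$ is a summand
of $M(X_c)$. Then $H^q(P_c)=\gr^W_qH^{q+c}(X)$.

The motive $Q_c=P_c^\vee\otimes\Lef^{d-c}$ is effective. Its $s$-forms are dual
to the part of $H^{2d-p}(X)$ of Hodge type $(d-p,d-c)$, where $p=c+s$. For $c>0$
this part vanishes, because $\Phi(X)=0$. By (G) we have $Q_c=Q_c'\otimes\Lef$
with $Q_c'$ effective. Therefore
\[ \Hom(P_c,\Q(d)[2d-c])=\Hom(\Q,Q'_c(c+1)[c+2])=0 \]
by duality and \eqref{vanish}. This proves Conjecture R.
\end{proof}

\section*{Glossary}

\begin{tabular}{lll}
$\Omega^p(X)$ & $F^pH^p(X,\C)$, holomorphic $p$-forms & \ref{sec:pre}\\
$\Omega^+(X)$ & forms of positive degree & \ref{sec:pre}\\
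$\Cor(T,S)$ & birational correspondences from $T$ to $S$ & \ref{sec:bir}\\
$\Bir$ & birational Chow motives & \ref{sec:bir}\\
odd variety & no forms of positive even degree & \ref{odd}\\
$\wc(M)$ & weight complex of $M$ & \ref{sec:cons}\\
$\Psi(X)$ & $H^{2d-1}_c(X,\Q(d-1))$ & \ref{PhiPsi}\\
$\Phi(X)$ & Hodge theoretic counterpart of $\Psi(X)$ & \ref{PhiPsi}
\end{tabular}

\end{document}
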